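\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\NS}{{\mathit{NS}}}
\newcommand{\Pic}{{\mathit{Pic}}}
\newcommand{\Conf}{{\mathit{Conf}}}

\begin{document}

\title[On a fake quadric]{On a fake quadric with infinite virtually nilpotent fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a surface of general type with $p_g=q=0$ and $K^2=8$ as a free quotient of a surface that is finite over its image in an abelian fourfold, and we show that its fundamental group is virtually nilpotent but not virtually abelian. It follows that eight is the largest value of $K^2$ for a minimal surface of general type with $p_g=0$ and infinite amenable fundamental group.
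\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a minimal complex surface of general type with $p_g(S)=0$. Then $q(S)=0$ and $1\leq K_S^2\leq 9$. If $K_S^2=8$, the surface has the Betti numbers of $\bbP^1\times\bbP^1$ and is called a {\em fake quadric}. Bauer, Catanese and Pignatelli have asked which fundamental groups occur for a given value of $K_S^2$, and up to which value finite groups occur~\cite[questions 3 and 5]{BCP}. For $K_S^2=9$ the universal cover is a ball, and until recently all known fake quadrics were quotients of the bidisk. Szab\'o has now found one that is not aspherical~\cite{Sz}, and Borisov and Rito one with finite fundamental group~\cite{BR}; see also~\cite{Three}. This settles the question for finite groups.

In this paper we settle the corresponding question for infinite groups of polynomial growth, and more generally for infinite amenable groups. The best previous examples known to us are the primary Burniat surfaces and the Kulikov surfaces. They have $K^2=6$, and their fundamental groups contain $\bbZ^6$ with finite index~\cite[table~1]{BCP}.

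\medskip

In section~\ref{sec:kummer} we study a K3 surface $Z$ which is the Kummer surface of an abelian surface $A$ in two different ways. The fibre product $Y$ of the two double covers of $Z$ maps to $A\times A$. In section~\ref{sec:action} we pass to an isogenous fourfold and obtain the following.

\begin{prop} \label{prop:main}
There is a connected \'etale double cover $\hat Y\to Y$ with a free action of a group $G$ of order $16$ such that $S=\hat Y/G$ is a fake quadric. Its canonical class is ample and its intersection form is even.
\end{prop}

The rest of the paper is about the fundamental group of this surface. Our main result is

\begin{thm} \label{thm:main}
The fundamental group of $S$ has a nilpotent subgroup of finite index, but no abelian subgroup of finite index. In particular it is infinite and of polynomial growth.
\end{thm}

\begin{cor} \label{cor:main}
The largest value of $K^2$ for a minimal surface of general type with $p_g=0$ and infinite amenable fundamental group is eight. It is attained by a surface whose universal cover is Stein but carries no nonconstant bounded holomorphic function.
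\end{cor}

We remark that fibre products of Kummer covers were introduced by Bogomolov and Tschinkel~\cite{BT} and studied further in~\cite{RS}. The elliptic curves that we use on $A$ come from an arrangement of Hirzebruch~\cite{Hi}, which also underlies the surfaces with $p_g=q=2$ and $K^2=8$ in~\cite{PRR}. Szab\'o's construction passes through an Enriques surface, and we do not know whether his surface is isomorphic to ours. What is new in theorem~\ref{thm:main} is the structure of the fundamental group, not the failure of uniformization by the bidisk.

\medskip

The proof of the theorem has three steps, none of which needs a computer. In sections~\ref{sec:genusfour} and~\ref{sec:degeneration} we show that $\pi_1(S)$ is commensurable with the fundamental group of one of Schoen's surfaces~\cite{Sch}, which degenerate into the union of the square and the Jacobian of a curve of genus two. The first lower central quotients of these groups have been studied in~\cite{Sch}, \cite{CMR} and~\cite{Be}, but we need to control the whole group. For this we read off from the degeneration a set of braid relations in section~\ref{sec:braids}. In section~\ref{sec:solvable} we show that these relations force solvability, by commutator calculations similar to those for Sidki's weak commutativity groups~\cite{Si}. A theorem of Delzant~\cite{De} then gives virtual nilpotence.

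\section{Two Kummer structures} \label{sec:kummer}

Put $\zeta=e^{2\pi i/3}$ and $\theta=1+2\zeta=\sqrt{-3}$. We identify $\bbF_4=\bbZ[\zeta]/2$ with the set $\{0,1,\zeta,\zeta^2\}$ and write $\bar x=x^2$ for $x\in\bbF_4$. Consider
\[
 A=\bbC^2/L \quad\textnormal{where}\quad L=\{(x,y)\in\bbZ[\zeta]^2 \mid x\equiv y \bmod \theta\}.
\]
Since $L$ has index three in $\bbZ[\zeta]^2$, we have $L/2L=\bbF_4^2$. If $\lambda\in L$ reduces to $(x,y)\in\bbF_4^2$, we denote the point $\lambda/2\in A[2]$ by $[x,y]$. Put
\[
 v_0=(\theta,0) \quad\textnormal{and}\quad v_m=(1,m) \quad\textnormal{for}\quad m\in\{1,\zeta,\zeta^2\}.
\]
Any two of these four vectors form a $\bbZ[\zeta]$-basis of $L$. So the lines $\bbC v_m$ define elliptic curves $E_m\subset A$ with $E_m\cdot E_n=1$ for $m\neq n$.

Let $\tilde A$ be the blow-up of $A$ in $A[2]$ and $p:\tilde A\to Z=\tilde A/\pm 1$ the map to the Kummer surface. We denote by $P_{x,y}\subset Z$ the image of the exceptional curve over $[x,y]$, and by $Q_{m,c}\subset Z$ the image of the strict transform of $E_m+[0,c]$. Each of the divisors
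\[
 P=\sum P_{x,y} \quad\textnormal{and}\quad Q=\sum Q_{m,c}
\]
consists of sixteen disjoint smooth rational curves, and
\begin{equation} \label{eq:incidence}
 P_{x,y}\cdot Q_{m,c}=\begin{cases} 1 & \textnormal{if } y+c=mx,\\ 0 & \textnormal{otherwise.}\end{cases}
\end{equation}
Thus $D=P+Q$ has $64$ nodes. It has degree two on each of its components, and $D^2=64$.

\begin{lem} \label{lem:ns}
The components of $D$ generate $\NS(Z)$, the transcendental lattice of $Z$ is $T\cong A_2(2)$, and $D$ is ample.
\end{lem}

{\em Proof.} The Gram matrix of the $E_m$ has determinant $-3$, so these curves form a basis of $\NS(A)$ and the transcendental lattice of $A$ is $A_2$. Hence $T\cong A_2(2)$ by~\cite[ch.~VIII]{BHPV}, and $\NS(Z)$ has discriminant $12$ up to sign.

Let $F_m$ be the sum of $2Q_{m,c}$ and the four components of $P$ which meet $Q_{m,c}$. This is a fibre of $Z\to (A/E_m)/\pm1$, so its class does not depend on $c$. It is orthogonal to all $P_{x,y}$, and $F_m\cdot F_n=2$ for $m\neq n$. Thus the $P_{x,y}$ and the $F_m$ span a lattice $N_0$ of rank $20$ and discriminant $2^{20}\cdot 3$ up to sign. The span of the $Q_{m,c}$ in $\frac12N_0/N_0$ maps onto $\bbF_2^4$ via the coefficients of the $F_m$. The kernel contains the classes $Q_{m,c}+Q_{m,c'}$ with $c\neq c'$. Viewed as functions $\bbF_4^2\to\bbF_2$, these are the nonconstant $\bbF_2$-affine functions of $y+mx$, and they span the five-dimensional space of all affine functions. So the lattice generated by the components of $D$ contains $N_0$ with index at least $2^9$. Its discriminant is then at most $12$ in absolute value, and it equals $\NS(Z)$.

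Finally, a curve of degree zero with respect to $D$ would be disjoint from $D$ and hence numerically trivial. So $D$ is ample by the Nakai criterion. \qed

\medskip

We will use the translations $t_{x,y}$ by the points $[x,y]$ and the linear maps
\[
 \delta(x,y)=(\zeta x,y), \qquad I(x,y)=\theta^{-1}(x+2y,\,x-y).
\]
Note that $I^2=-1$, $Iv_0=v_1$ and $Iv_\zeta=v_{\zeta^2}$. So both linear maps preserve $L$ and permute the curves $E_m$, and $I[x,y]=[x,x+y]$. We denote the induced automorphisms of $Z$ by the same letters.

\begin{lem} \label{lem:tau}
There is an involution $\tau$ of $Z$ with $\tau(P_{x,y})=Q_{\bar x,\bar y}$. It satisfies
\[
 \tau\delta=\delta\tau, \qquad \tau\, t_{1,0}\,\tau=I, \qquad \tau\, t_{0,y}\,\tau=t_{0,\bar y}.
\]
\end{lem}

{\em Proof.} The permutation $P_{x,y}\leftrightarrow Q_{\bar x,\bar y}$ respects~\eqref{eq:incidence}, so it defines an isometry of $\NS(Z)$. The three relations hold on $\NS(Z)$, because $\delta(Q_{m,c})=Q_{\bar\zeta m,c}$ and $t_{x,y}(Q_{m,c})=Q_{m,c+y+mx}$.

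The isometry group $\mathfrak S_3\times\{\pm1\}$ of $T$ maps isomorphically to the automorphism group of $T^*/T\cong(\bbZ/2)^2\oplus\bbZ/3$. Hence every isometry of $\NS(Z)$ extends uniquely to $H^2(Z,\bbZ)$, and the relations persist for the extensions. Now $\delta$ acts on $T$ by a rotation of order three. Our involution commutes with it and therefore acts on $T$ by $\pm1$. So it is a Hodge isometry fixing the ample class $D$, and the Torelli theorem~\cite[VIII.11]{BHPV} applies. \qed

\medskip

The next lemma is the reason why our group will act freely. Let $B\subset A[2]$ be the subgroup of all points $[0,y]$, and put $t=t_{0,1}$.

\begin{lem} \label{lem:key}
If $a,b\in A$ satisfy $2a=2b=[0,1]$ and $p(b)=\tau p(a)$, then $a-b\in B$.
\end{lem}

{\em Proof.} The fixed points of $t$ on $Z$ are the images of the points $a$ with $2a=[0,1]$. For these $-a\equiv a \bmod B$, so the set of $B$-orbits of fixed points is
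\[
 \{a\in A\mid 2a=[0,1]\}/B .
\]
This is a torsor under $A[2]/B=\bbF_4$. Both $\delta$ and $\tau$ act on it by lemma~\ref{lem:tau}. The action of $\delta$ is affine with linear part $\zeta$, hence a $3$-cycle. No element of order two in $\mathfrak S_4$ commutes with a $3$-cycle, so $\tau$ acts trivially. \qed

\begin{lem} \label{lem:fixed}
The fixed locus of $\tau$ is a smooth connected curve $R_0$ of genus two, on which $t$ induces the hyperelliptic involution. It meets $D$ in precisely eight points. These are nodes of $D$, and $R_0$ is transverse to both branches.
\end{lem}

{\em Proof.} The fixed points on $D$ are the nodes $P_{x,y}\cap Q_{\bar x,\bar y}$, which correspond to the eight solutions of $y+\bar y=x\bar x$. At each of them $\tau$ exchanges the two branches.

Let $\alpha$ be the adjacency operator of the dual graph of $D$. Then $\NS(Z)\otimes\bbQ$ is the quotient of $\bbQ^{32}$ by $\ker(\alpha-2)$. Two distinct curves $P_{x,y}$ and $P_{x',y'}$ have one common neighbour if $x\neq x'$ and none otherwise. So on the span of the $P_{x,y}$ the operator $\alpha^2$ has the eigenvalues $16$, $4$ and $0$, the first one being simple. Hence $\alpha$ has the eigenvalues $\pm4,\pm2,0$. Let $e_\lambda$ be the trace of $\tau$ on the eigenspace for $\lambda$. Then $e_4=1$. Changing the sign of all $Q_{m,c}$ anticommutes with both $\alpha$ and $\tau$, so $e_{-\lambda}=-e_\lambda$. Since sixteen components of $D$ meet their image under $\tau$, we get
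\[
 16=\mathrm{tr}(\tau\alpha)=8+4e_2 .
\]
Thus $\tau$ has trace $-e_2=-2$ on $\NS(Z)$, and its Lefschetz number is its trace $\pm2$ on $T$. A symplectic involution has Lefschetz number eight. So $\tau$ is antisymplectic, and its fixed locus $R_0$ is a smooth curve with Euler number $-2$.

By lemma~\ref{lem:tau} the automorphism $h=I\circ t_{1,\zeta}$ commutes with $\tau$. It is given by $h[x,y]=[x+1,x+y+\zeta^2]$, so $\langle h,\delta\rangle$ is transitive on the eight nodes. Every component of $R_0$ meets the ample divisor $D$. Hence all components have the same genus, which forces $R_0$ to be connected of genus two. Finally, $t$ is the commutator of $h$ and $\delta h\delta^{-1}$, so it has determinant one on $H^0(R_0,\Omega^1)$. It acts nontrivially on $R_0$, as it has only finitely many fixed points. Hence it acts by $-1$ on differentials. \qed

\section{A free action} \label{sec:action}

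The fibre product of the double covers of $Z$ branched along $P$ and along $Q$ is the smooth surface
\[
 Y=\{(a,b)\in\tilde A\times\tilde A \mid p(b)=\tau p(a)\}.
\]
Its canonical class is the pull-back of $D/2$ and hence ample. The nodes of $D$, the smooth part of $D$ and the complement of $D$ have Euler numbers $64$, $-64$ and $24$. So
\[
 K_Y^2=64 \quad\textnormal{and}\quad e(Y)=64-2\cdot 64+4\cdot 24=32 .
\]
The morphism $Y\to A\times A$ is finite, since $P\cap Q$ is finite.

Let $\phi:\bbF_4\to\bbF_2$ be the additive map with kernel $\{0,\zeta^2\}$. We also write $\phi$ for the homomorphism $L\to\bbF_2$, $(x,y)\mapsto\phi(x\bmod 2)$. It is invariant under $I$, and $\phi(v_0)=1$. Put
\[
 \Lambda=\{(\lambda,\mu)\in L\times L\mid \phi(\lambda)=\phi(\mu)\}, \qquad
 \hat A=\bbC^4/\Lambda, \qquad \hat Y=Y\times_{A\times A}\hat A .
\]

\begin{lem} \label{lem:q}
The surface $\hat Y$ is connected, and $H^0(\hat Y,\Omega^1)=H^0(\hat A,\Omega^1)$.
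\end{lem}

{\em Proof.} For $i\in\bbF_2$ let $P^i$ be the sum of the $P_{x,y}$ with $\phi(x)=i$, and $Q^i=\tau(P^i)$. The abelian surface $\bbC^2/\ker\phi$ gives a $(\bbZ/2)^2$-cover of $Z$. Its inertia group over $[x,y]=\lambda/2$ is generated by $a\mapsto\lambda-a$. So this cover is the fibre product of the double covers branched along $P^0$ and $P^1$, and the nontrivial translation changes the sign of both square roots. It follows that $\hat Y\to Z$ is a $(\bbZ/2)^3$-cover whose nontrivial characters have the branch divisors
\[
 P,\quad Q,\quad D \quad\textnormal{and}\quad P^i+Q^j \quad (i,j\in\bbF_2).
\]
None of these is zero, so $\hat Y$ is connected. Its irregularity is the sum of the numbers $h^1(Z,\calO(-\frac12\Gamma))$, where $\Gamma$ runs through the seven divisors. The divisors $P$ and $Q$ contribute $q(A)=2$ each, and the ample divisor $D$ contributes zero.

In $P^i+Q^j$ each component meets two others. The two values of $x$ which occur differ by $\zeta^2$, and the two slopes $m$ differ by $\zeta$. So four steps in the dual graph lead from $P_{x,y}$ to $P_{x,y+1}$, and the divisor consists of two disjoint cycles of length eight. These are two fibres of an elliptic pencil $|F|$, and $h^1(\calO(-F))=0$. Hence all one-forms come from the two copies of $A$. \qed

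\medskip

Now put $e=v_0/2$ and $f=e+Ie$. These vectors represent $[1,0]$ and $[0,1]$, and $If=f-v_0$. We define affine maps of $\bbC^2\times\bbC^2$ by
\[
 s(a,b)=(b+e,\;Ia), \qquad z(a,b)=(-a+\zeta f,\;b+\zeta^2f).
\]
They act on $\hat A$ and on $\tilde A\times\tilde A$. By the last two relations in lemma~\ref{lem:tau} they preserve $Y$, so they also act on $\hat Y$.

\begin{lem} \label{lem:free}
The maps $s$ and $z$ generate a group $G$ of order $16$ which acts freely on $\hat Y$.
\end{lem}

{\em Proof.} We have $s^4(a,b)=(-a+f,-b+If)$, so $s^8=1$. The map $z^2$ is the translation by $(0,2\zeta^2f)\in\Lambda$. Moreover
\[
 sz(a,b)-zs^5(a,b)=\bigl(-2\zeta f,\;2\zeta f+(1-\zeta)v_0\bigr),
\]
and this vector lies in $\Lambda$ because $1-\zeta\equiv\zeta^2 \bmod 2$. So on $\hat A$ we have the relations $s^8=z^2=1$ and $sz=zs^5$. The sixteen elements $s^iz^j$ have distinct linear parts.

The elements of order two are $s^4$, $z$ and $s^4z=s^{-1}zs$, and it suffices to treat these. The map $z$ has no fixed point even on $A\times A$. If $(a,b)\in\bbC^4$ represents a fixed point of $s^4$ on $\hat A$, then $(2a-f,\,2b-f+v_0)\in\Lambda$. Hence $\phi(2a-2b)=\phi(v_0)=1$. In $A$ we thus have $2a=2b=[0,1]$ but $a-b\notin B$. By lemma~\ref{lem:key} such a point is not in the image of $\hat Y$. \qed

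\medskip

{\em Proof of proposition~\ref{prop:main}.} The surface $S=\hat Y/G$ is smooth with ample canonical class, $K_S^2=8$ and $e(S)=4$. So $\chi(\calO_S)=1$. By lemma~\ref{lem:q} the element $s^4$ acts by $-1$ on $H^0(\hat Y,\Omega^1)$, hence $q(S)=p_g(S)=0$.

The covering involution of $\hat Y\to Y$ commutes with $G$ and induces an involution $\sigma$ of $S$. Its fixed points come from points of $Y$ with nontrivial stabilizer in $G$. These are fixed by $s^4$ and therefore finite in number. By the holomorphic Lefschetz formula $\sigma$ has four fixed points, and by the topological one it then acts trivially on $H^2(S,\bbQ)$. A general member $C$ of a very ample linear system avoids the fixed points, so $C^2=C\cdot\sigma(C)$ is even. Since $p_g(S)=0$, such classes generate $H^2(S,\bbZ)$. \qed

\section{Curves of genus four} \label{sec:genusfour}

We now turn to the fundamental group. Let us call a smooth connected projective surface $X$ {\em admissible} if $K_X^2=16$ and if it has commuting involutions $\rho,\rho'$ with the following properties.
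\begin{itemize}
\item Their fixed loci $R$ and $R'$ are smooth connected curves of genus four, with $R^2=R'^2=-2$ and $R\cdot R'=10$.
\item The quotient $X/\rho$ has irregularity at least two.
\end{itemize}

\begin{lem} \label{lem:admissible}
Let $[0,y]\in B$ act on $Y$ by $t_y=(t_{0,y},t_{0,\bar y})$. Then this action is free and $Y/B$ is admissible.
\end{lem}

{\em Proof.} The action is by translations, hence free, and the quotient has $K^2=16$. The involutions $\rho(a,b)=(b,a)$ and $\rho'(a,b)=(-b,-a)$ commute and normalize $B$. They are conjugate under $(a,b)\mapsto(-a,b)$, which commutes with $B$. The one-forms pulled back by $(a,b)\mapsto a+b$ are invariant under $\rho$ and $B$, which gives the second property.

By lemma~\ref{lem:fixed} the fixed locus of $\rho$ on $Y$ is a double cover $R_1\cong p^{-1}(R_0)$ of $R_0$ with eight branch points. It has genus seven and $K_Y\cdot R_1=D\cdot R_0=16$, so $R_1^2=-4$. For $y\notin\bbF_2$ the map $\rho t_y$ has square $t_1$ and hence no fixed point. The map $\rho t_1=t_\zeta\rho t_\zeta$ has the fixed locus $t_\zeta(R_1)$, which is disjoint from $R_1$. So the fixed locus on $Y/B$ is $R=R_1/t_1$. It has genus four and $R^2=-2$.

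The points of $R\cap R'$ are the fixed points of $\rho\rho'=-1$ on $R$. There are ten of them, since the quotient is $R_0/t\cong\bbP^1$. The intersections are transverse, as always for the fixed curves of two distinct commuting involutions. \qed

\medskip

Admissible surfaces are governed by the hyperelliptic curves on $(1,3)$-polarized abelian surfaces that were studied by Bor\'owka and Sankaran~\cite{BS}.

\begin{prop} \label{prop:commensurable}
There is a group which contains the fundamental group of every admissible surface as a subgroup of index two.
\end{prop}

{\em Proof.} Let $X$ be admissible. By adjunction $K_X\cdot R=K_X\cdot R'=8$, so the Hodge index theorem gives $K_X\equiv R+R'$. Each involution has ten fixed points on the fixed curve of the other one, and hence induces the hyperelliptic involution on it. So the image of $R'$ in the smooth surface $W=X/\rho$ is a $(-1)$-curve $E$ with $K_W\equiv E$. Contracting it gives a surface $A'$ with $K_{A'}\equiv0$ and $q\geq2$, that is, an abelian surface. We take the image of $E$ as the origin.

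The branch curve $\bar R\subset W$ has $\bar R^2=-4$ and meets $E$ transversely in its ten Weierstrass points. So its image in $A'$ has self-intersection $96$. The induced homomorphism $JR\to A'$ kills the differences of Weierstrass points, and these generate $JR[2]$. Hence the map $R\to A'$ is of the form $2j$, where $j:R\to A'$ transforms the hyperelliptic involution into $-1$. The curve $j(R)$ is birational to $R$ and has self-intersection $96/16=6$. Its arithmetic genus is four, so it is smooth. It is symmetric and contains precisely ten points of $A'[2]$.

The line bundle $\mathcal L=\calO(j(R))$ is symmetric of type $(1,3)$. Lift $-1$ to it so that the equation of $j(R)$ is invariant. By the holomorphic Lefschetz formula the trace on $H^0(\mathcal L)\cong\bbC^3$ is $(6-10)/4=-1$. Thus $j(R)$ is the divisor $C_{\mathcal L}$ of the unique one-dimensional eigenspace, and $\bar R$ is the strict transform of its image under multiplication by two. The symmetric line bundles defining the same polarization are the translates of $\mathcal L$ by $A'[2]$, as the polarization has odd degree. So the pair $(W,\bar R)$ depends only on the polarized surface $A'$.

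Over the Siegel upper half space there is a family containing all $(1,3)$-polarized abelian surfaces, with a symmetric line bundle $\mathcal L$, and the curves $C_{\mathcal L}$ vary holomorphically. Where $C_{\mathcal L}$ is smooth, it contains ten two-torsion points by the same trace formula, and multiplication by two lifts to a family of maps from $C_{\mathcal L}$ to the blow-up of the origin. The locus where $C_{\mathcal L}$ is smooth and this map is an embedding is the complement of a closed analytic subset, hence connected. By Ehresmann's theorem all the pairs $(W,\bar R)$ are therefore diffeomorphic. Finally, $\pi_1(X)$ has index two in the quotient of $\pi_1(W\setminus\bar R)$ by the normal closure of the square of a meridian. \qed

\section{A degeneration} \label{sec:degeneration}

Let $C$ be a smooth curve of genus two, embedded as the theta divisor $\Theta$ in $J=\Pic^1(C)$. Gluing $\Theta$ to the diagonal $\Delta\subset C\times C$ gives a normal crossing surface
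\[
 V=(C\times C)\cup J .
\]
Its dualizing sheaf is ample, and $K_V^2=(K_{C\times C}+\Delta)^2+\Theta^2=16$. Schoen has proved that $V$ is smoothable~\cite{Sch}; see also~\cite[sect.~2]{CMR}. We need an equivariant version of this result.

\begin{prop} \label{prop:smoothing}
For the curve $C:y^2=x^6+1$, the surface $V$ has a smoothing over a disk whose total space is smooth and whose other fibres are admissible.
\end{prop}

{\em Proof.} The pairs $(C\times C,\Delta)$ and $(J,\Theta)$ have no vector fields, and each has a three-dimensional space of first order deformations. For the first pair this space maps isomorphically to $H^1(C,\calT_C)$. So $h^0(\calT_V)=0$ and $h^1(\calT_V)=3$. Furthermore $\calT^1_V=N_\Delta\otimes N_\Theta\cong\calO_C$. Varying $C$ gives three moduli of singular surfaces, and the general one is smoothable. By openness of versality the Kuranishi space of $V$ thus has dimension at least four. Hence it is smooth of dimension four, and its tangent space maps onto $H^0(\calT_V^1)\cong\bbC$.

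Consider the bielliptic involutions $\beta(x,y)=(-x,y)$ and $\beta'(x,y)=(-x,-y)$. Each has two fixed points, and they have none in common. Let $\rho$ act on $C\times C$ by $(c_1,c_2)\mapsto(\beta c_2,\beta c_1)$ and on $J$ by $\beta_*$, and define $\rho'$ in the same way from $\beta'$. These are commuting involutions of $V$. The fixed locus of $\rho$ on $C\times C$ is the graph $\Gamma$ of $\beta$. Topologically $\beta$ exchanges the two handles of $C$, so the fixed locus on $J$ is a connected elliptic curve $E$. The curves $\Gamma$ and $E$ meet the double curve transversely in the two fixed points of $\beta$. At these points $\rho$ acts trivially on both normal directions, so it acts trivially on $H^0(\calT^1_V)$. The same holds for $\rho'$, with fixed curves $\Gamma'$ and $E'$.

The Kuranishi family is universal, so $\langle\rho,\rho'\rangle$ acts on it. After linearizing the action on the base we find a pointwise fixed disk whose tangent vector has nonzero image in $H^0(\calT_V^1)$. Over this disk the total space is smooth, and the nearby fibres $X$ are smooth and projective with $K_X^2=16$.

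The fixed locus of $\rho$ in the total space is a smooth surface, whose central fibre is the nodal curve $\Gamma\cup E$ of arithmetic genus four. Hence the fixed locus $R\subset X$ is smooth and connected of genus four, with $R^2=\Gamma^2+E^2=-2$, and likewise for $R'$. The graphs $\Gamma$ and $\Gamma'$ meet over the six Weierstrass points. The curves $E$ and $E'$ are translates of $\ker(1-\beta)$ and $\ker(1+\beta)$, so $E\cdot E'=4$. Thus $R\cdot R'=10$. Finally, $H^1(V,\bbQ)\cong H^1(C\times C,\bbQ)$ injects into $H^1(X,\bbQ)$, and its $\rho$-invariant part has dimension four. \qed

\section{Braid relations} \label{sec:braids}

Let $X$ be a smooth fibre in proposition~\ref{prop:smoothing}. Take two oriented lattices of rank two and let $\calU$ and $\calV$ be their sets of primitive vectors. We write $\bar u=-u$. The goal of this section is

\begin{prop} \label{prop:relations}
The group $\pi_1(X)$ is generated by elements $u_i$, for $u\in\calU\sqcup\calV$ and $i\in\bbZ/3$, which satisfy the following relations.
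\begin{enumerate}
\item[\em (R1)] $u_1u_2u_3=1$.
\item[\em (R2)] $u_i$ commutes with $\bar u_j$ for all $i,j$, and $w_i=u_i\bar u_i$ does not depend on $u$.
\item[\em (R3)] $(a+b)_i=a_ib_i$ for every positive basis $(a,b)$ of either lattice.
\item[\em (R4)] $u_i$ commutes with $v_i$ for all $u\in\calU$ and $v\in\calV$.
\end{enumerate}
\end{prop}

The two lattices correspond to the two handles of $C$, and we first consider a single handle. Let $E=\bbC/\Omega$ be an elliptic curve. Blow up the origin in the surface $E^3/E$ of triples $(z_1,z_2,z_3)$ up to translation. For $\{i,j,k\}=\{1,2,3\}$ let $\Delta_i$ be the strict transform of the curve $z_j=z_k$, identified with $E$ by $z_i-z_j$. Let $\calK$ be the complement of these three curves. It meets the exceptional curve in
\[
 \Sigma=\bbP^1\setminus\{p_1,p_2,p_3\} \quad\textnormal{with}\quad p_i\in\Delta_i .
\]
Choose a base point in $\Sigma$ and arcs to the $p_i$ such that the corresponding positive loops $\gamma_i$ generate $\pi_1(\Sigma)$ and satisfy $\gamma_1\gamma_2\gamma_3=1$. Let $H_i$ be the fundamental group of a punctured tubular neighbourhood of $\Delta_i$, mapped to $\pi_1(\calK)$ along the $i$-th arc. Since $\Delta_i^2=-1$, this is a Heisenberg group. It is an extension of $\Omega$ by an infinite cyclic centre whose generator $w_i$ maps to $\gamma_i$, and the commutator is the intersection form up to a sign that does not depend on $i$.

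\begin{lem} \label{lem:handle}
The primitive vectors $u\in\Omega$ have lifts $u_i\in H_i$ whose images generate $\pi_1(\calK)$ and, for a suitable orientation of $\Omega$, satisfy {\em (R1), (R2)} and {\em (R3)}.
\end{lem}

{\em Proof.} Define $\calK_u$ in the same way as $\calK$, with $E$ replaced by $\bbC/\bbZ u$. We identify the latter with $\bbC^*$ by $z\mapsto\exp(2\pi iz/u)$. To a triple in $\bbC^*$ attach the images of $0$ and $\infty$ under the M\"obius transformation with $z_i\mapsto p_i$. This gives an isomorphism
\[
 \calK_u\;\cong\;\Sigma\times\Sigma
\]
under which the exceptional curve becomes the diagonal. Indeed, for $(p_1,p_2,p_3)=(0,1,\infty)$ the inverse sends $(\xi,\eta)$ to the triple $(\xi/\eta,\,(1-\xi)/(1-\eta),\,1)$.

The open subset of $\calK_u$ where all $|z_i/z_j|$ are close to one maps to $\calK$. It has the same fundamental group as $\calK_u$: outside the exceptional curve the inclusion is a homotopy equivalence, and on both sides this curve kills the same meridian. So we get a homomorphism $\pi_1(\Sigma)\times\pi_1(\Sigma)\to\pi_1(\calK)$ which is the natural one on the diagonal. Let $u_i$ be the image of $(\gamma_i,1)$. Replacing $u$ by $\bar u$ exchanges $0$ and $\infty$, so $\bar u_i$ is the image of $(1,\gamma_i)$. This gives (R1) and (R2).

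If $\xi$ and $\eta$ are both close to $p_i$, the triple lies in the tubular neighbourhood of $\Delta_i$. Using loops in this region we can view $u_i$ and $\bar u_i$ as elements of $H_i$, with product $w_i$. The formula for the triple shows that $u_i$ lifts $u$. For a basis $(a,b)$ we thus have $a_ib_i=(a+b)_iw_i^k$ with some $k\in\bbZ$. The involution $-1$ of $\calK$ fixes $\Sigma$ pointwise and sends $u_i$ to $\bar u_i=w_iu_i^{-1}$. Applying it gives $b_ia_i=(a+b)_iw_i^{1-k}$. Hence $a_ib_i=b_ia_iw_i^{2k-1}$, and so $k=0$ for all bases of one of the two orientations. This is (R3).

Finally, $\calK\setminus\Sigma$ is fibred over $E\setminus\{0\}$ by $z_2-z_3$. The image of the fundamental group of the fibre is generated by $H_1$ and $\gamma_3$, and $H_2$ provides lifts of generators for the base. So the $H_i$ generate $\pi_1(\calK)$, and each $H_i$ is generated by the $u_i$. \qed

\medskip

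{\em Proof of proposition~\ref{prop:relations}.} Since the total space of the smoothing is smooth, $X$ is obtained by removing tubular neighbourhoods of $\Delta$ and $\Theta$ from the components of $V$ and identifying the boundaries as circle bundles over $C$. Call this common boundary $U$. Write $C=C'\cup C''$ as a union of two once-punctured tori which overlap in an annulus. Let $c$ be the core of the annulus and $\tilde c$ its lift to $U$ given by its tangent vectors, using $N_\Delta=\calT_C$.

Let us recall the fundamental group of $J\setminus\Theta$; compare~\cite{No}. This surface is affine, so $\pi_1(U)$ surjects onto its fundamental group and the meridian is central. The equation of $\Theta$ is a section of the $\bbC^*$-bundle $\calO_J(\Theta)^\times$ over $J\setminus\Theta$, and it therefore induces an isomorphism $\pi_1(J\setminus\Theta)\cong\pi_1(\calO_J(\Theta)^\times)$. The latter group is a central extension of $H_1(C,\bbZ)$ by $\bbZ$, whose commutator is the intersection form up to sign. Writing $\Conf$ for the space of ordered pairs of distinct points, we deduce:
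\begin{enumerate}
\item[(a)] The map $\pi_1(\Conf(C))\to\pi_1(X)$ is surjective.
\item[(b)] Loops in $U$ over $C'$ commute in $\pi_1(X)$ with loops in $U$ over $C''$.
\item[(c)] The loop $\tilde c$ is trivial in $\pi_1(X)$.
\end{enumerate}
To see (c), note that $c$ bounds a disk in $J$. Together with this disk each half of $C$ forms a torus on which $\calO_J(\Theta)$ has degree one. So the lift of $c$ that extends over the disk is the one whose relative Euler numbers on the two halves are equal. This lift is $\tilde c$, because the two halves have the same Euler number.

Identify the annulus with $\bbC^*$ so that $0$ is the puncture of $C'$ and $\infty$ is the puncture of $C''$. Then $\Conf(\bbC^*)\cong\bbC^*\times\Sigma$ via $(z_1,z_1/z_2)$. An orientation preserving diffeomorphism $C'\cong E\setminus\{0\}$ identifies $\Conf(C')$ with $\calK\setminus\Sigma$, where we put $z_3=0$. The loop in the factor $\bbC^*$ is the meridian of $\Sigma$, and for $z_1$ close to $z_2$ it is $\tilde c$. By (c) we get a homomorphism $j':\pi_1(\calK)\to\pi_1(X)$. For $C''$ we use the coordinate $1/z$ and exchange the two points, which leaves $z_1/z_2$ unchanged. This gives a second homomorphism $j''$ that agrees with $j'$ on $\pi_1(\Sigma)$. The fibration $\Conf(C)\to C$ shows that $\pi_1(\Conf(C))$ is generated by the groups for $C'$ and $C''$. So by (a) the images of $j'$ and $j''$ generate $\pi_1(X)$.

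In view of lemma~\ref{lem:handle} it remains to see that $j'(H_i)$ commutes with $j''(H_i)$. For $i=3$ this is (b). For $i=1$ the arc ends at a configuration with $|z_2|\ll|z_1|$, so a circle $|z|=r$ separates the two points on $C$. The group $j'(H_1)$ is generated by loops in which the first point moves on its side of the circle while the second point is at rest. The group $j''(H_1)$ is generated by loops in which the second point moves on the other side while the first is at rest. Such loops commute. The case $i=2$ is symmetric. \qed

\section{Solvability} \label{sec:solvable}

The argument in this section is purely algebraic. Our conventions are $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, so that
\[
 [xy,z]=[x,z]^y\,[y,z] \quad\textnormal{and}\quad [x,yz]=[x,z]\,[x,y]^z .
\]
We will often use that a subgroup which is normalized by a group $F$ and centralized by a group $F'$ is centralized by $[F,F']$.

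\begin{prop} \label{prop:solvable}
Any group $\Pi$ generated by elements $u_i$ which satisfy {\em (R1)--(R4)} is solvable.
\end{prop}

The relations are invariant under the shift $i\mapsto i+1$ and under the exchange of $\calU$ and $\calV$. So every statement below has a {\em shifted} and a {\em mirror} version. For $u\in\calU$ and $v\in\calV$ we put
\[
 F_u=\langle u_1,u_2\rangle, \qquad F_v=\langle v_1,v_2\rangle, \qquad W=\langle w_1,w_2\rangle, \qquad N(u,v)=[F_u,F_v].
\]
We have $w_1w_2w_3=1$ and $W\subseteq F_uF_{\bar u}$. On elements that commute with $F_{\bar u}$, conjugation by $w_i$ and by $u_i$ agree. In particular $W$ normalizes $F_u$, $F_v$ and $N(u,v)$.

\begin{lem} \label{lem:d}
We have $[u_1,v_2]=[v_1,u_2]$. The conjugates under $W$ of this element $d(u,v)$ generate $N(u,v)$, and $N(u,v)$ is centralized by $F_{\bar u}$ and $F_{\bar v}$. Moreover
\[
 [u_1,u_2]=d(u,v)\,d(u,\bar v) \quad\textnormal{and}\quad [u_2,v_3]=d(u,v)^{w_1^{-1}}.
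\]
\end{lem}

{\em Proof.} By (R1) and (R4) we have $1=[u_1u_2,v_1v_2]=[u_1,v_2]^{u_2}[u_2,v_1]^{v_2}$. Here $\bar u_2$ commutes with the first commutator and $\bar v_2$ with the second. So both exponents can be replaced by $w_2$, which proves the first claim. The two expressions for $d(u,v)$ show that it commutes with $\bar u_1,\bar u_2,\bar v_1,\bar v_2$. Hence the group generated by its conjugates under $W$ is centralized by $F_{\bar u}$ and $F_{\bar v}$. It is then normalized by $F_u$ and $F_v$, so it equals $N(u,v)$. Finally,
\[
 [u_1,u_2]=[u_1,w_2]=[u_1,\bar v_2v_2]=d(u,v)\,d(u,\bar v)^{v_2}=d(u,v)\,d(u,\bar v)
\]
and $[u_2,v_3]=[u_2,v_2^{-1}v_1^{-1}]=[u_2,v_1^{-1}]=d(u,v)^{v_1^{-1}}$. \qed

\medskip

For $b\in\calU$ let $M(b,v)$ be the group generated by $N(b,v)$ and all $N(a,v)$ for which $(a,b)$ is a positive basis. Fix such a basis and put $d=d(b,v)$ and $e_n=d(a+nb,v)$ for $n\in\bbZ$. Expanding the two expressions for $e_{n+1}$ by (R3), we get
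\begin{equation} \label{eq:shift}
 e_{n+1}=e_n^{b_1}\,d=d\,e_n^{b_2}.
\end{equation}
So the group $M_0$ generated by $N(b,v)$ and the $e_n$ is normalized by $F_b$. Its conjugates under $W$, or equivalently under $F_{\bar b}$, generate $M(b,v)$.

\begin{lem} \label{lem:M}
With these notations the following holds.
\begin{enumerate}
\item[\em (a)] $M(b,v)$ is normalized by $F_b$ and $F_{\bar b}$, and centralized by $N(b,\bar v)$.
\item[\em (b)] Each $e_n$ acts on $N(b,v)$ like $w_1^{-1}w_2$. So $N(b,v)$ is normal in $M(b,v)$.
\item[\em (c)] $N(b,v)$ is nilpotent.
\item[\em (d)] $e_{n+3}\equiv e_n$ modulo $N(b,v)$.
\end{enumerate}
\end{lem}

{\em Proof.} Part (a) follows from the above, since $M(b,v)$ is centralized by $F_{\bar v}$. By lemma~\ref{lem:d} the element $\kappa=[b_1,b_2]$ then acts on $M(b,v)$ like $d$. Let both sides of $b_1b_2=b_2b_1\kappa$ act on $e_{n-2}$. By~\eqref{eq:shift} the result is
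\[
 d^{-1}\,e_n\,(d^{b_2})^{-1}=d^{-1}\,(d^{b_1})^{-1}\,e_n .
\]
With $\epsilon=b_1^{-1}b_2$, this says that $d^{b_1}$ is fixed by the automorphism $\eta_n$ of $M(b,v)$ given by conjugation with $e_n\epsilon^{-1}$. We have $\epsilon^{b_1}=\epsilon\kappa^{-1}$ and $\epsilon^{b_2}=\kappa^{-1}\epsilon$, so~\eqref{eq:shift} gives
\[
 \eta_n^{b_1}=\eta_{n+1} \quad\textnormal{and}\quad \eta_n^{b_2}=\eta_{n+1}^{\kappa}.
\]
Thus the $\eta_n$ are permuted by $b_1$ and by $b_2\kappa^{-1}=b_2^{b_1}$, hence by $F_b$. Their common fixed subgroup is therefore stable under $F_b$. It contains $d^{b_1}$ and hence all of $N(b,v)$. This proves (b).

By (b) the element $w_1e_nw_1^{-1}$ acts on $N(b,v)$ like $w_2w_1^{-1}$. By the shifted version of (b) and the last formula in lemma~\ref{lem:d}, it also acts like $w_2^{-1}w_3=w_2^{-2}w_1^{-1}$. So $w_2^3$ acts trivially, and by shifting so do $w_1^3$ and $w_3^3$. Hence $W$ acts on $N(b,v)$ through the Euclidean triangle group of type $(3,3,3)$, whose commutator subgroup is abelian. Since $d$ acts like $[w_1,w_2]$, the inner automorphisms of $N(b,v)$ commute with each other. This proves (c).

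Finally, shift the second formula in~\eqref{eq:shift} and conjugate it by $w_1$. This gives $e_{n+1}=d\,e_n^{g}$ with $g=b_3^{b_1}=b_1^{-1}b_2^{-1}$. Modulo $N(b,v)$ we have $e_n^g\equiv e_{n-2}$ by~\eqref{eq:shift}, and (d) follows. \qed

\begin{lem} \label{lem:Nv}
The group $N_v$ generated by all $N(u,v)$ with $u\in\calU$ is nilpotent, and it is normalized by every $F_u$. For any basis $(a,b)$ it is generated by the eight groups $N(u,v)$ with $\pm u\in\{a,b,a+b,a-b\}$, and also by $M(b,v)$ and $N(\bar b,v)$.
\end{lem}

{\em Proof.} By lemma~\ref{lem:M}(d) the eight groups generate $\langle M(b,v),M(\bar b,v)\rangle$. So the latter group does not change if we replace $b$ by $a$. Any two primitive vectors are joined by a chain in which consecutive vectors form a basis. Hence this group does not depend on $b$ and equals $N_v$. It is normalized by $F_b$ by lemma~\ref{lem:M}(a).

The product $d(u,v)\,d(\bar u,v)=[v_1,v_2]$ is independent of $u$, so $M(b,v)$ and $N(\bar b,v)$ already generate $N_v$. The first of these groups normalizes $N(b,v)$ and the second one centralizes it. So every $N(b,v)$ is a nilpotent normal subgroup of $N_v$, and $N_v$ is nilpotent by Fitting's theorem. \qed

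\begin{lem} \label{lem:normal}
If $(v',v)$ is a positive basis, then $N_{v'}$ normalizes $N_v$.
\end{lem}

{\em Proof.} Fix $b\in\calU$. Since $W$ normalizes $N_v$, it suffices to treat the element $x=d(b,v')$. Let $(a,b)$ be any positive basis and put $v''=v'-v$. We can expand $d(a+b,v''+v)$ by the first formula in~\eqref{eq:shift} and its mirror version, in either order. This gives
\[
 d(a,v'')^{v_1b_1}\,d(a,v)^{b_1}\,d(b,v'')^{v_1}\,d \;=\; d(a,v'')^{b_1v_1}\,d(b,v'')^{v_1}\,d(a,v)^{b_1}\,d .
\]
As $b_1$ commutes with $v_1$, it follows that $d(a,v)^{b_1}=d(a+b,v)\,d^{-1}$ commutes with $d(b,v'')^{v_1}=x\,d^{-1}$. By the mirror version of lemma~\ref{lem:M}(b) the element $x$ normalizes $N(b,v)$, and we have just seen that it commutes with all $e_n$ modulo this group. So it normalizes $M_0$. It commutes with $F_{\bar b}$ and therefore normalizes $M(b,v)$ as well. By the mirror version of lemma~\ref{lem:M}(a) it centralizes $N(\bar b,v)$. Now lemma~\ref{lem:Nv} applies. \qed

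\medskip

{\em Proof of proposition~\ref{prop:solvable}.} Let $N$ be the group generated by all $N(u,v)$. By lemma~\ref{lem:Nv} and its mirror version it is normal in $\Pi$ and generated by eight of the groups $N_v$. For any given $v$ it is also generated by $N_v$, $N_{\bar v}$ and the $N_{v'}$ with $(v',v)$ positive. The group $N_{\bar v}$ centralizes $N_v$, because $N_v$ is normalized by all $F_u$ and centralized by $F_{\bar v}$. So by lemma~\ref{lem:normal} each $N_v$ is normal in $N$, and $N$ is nilpotent by Fitting's theorem.

Modulo $N$ every $F_u$ commutes with every $F_v$, so $W\subseteq F_uF_{\bar u}\cap F_vF_{\bar v}$ becomes central. It remains to see that $\Pi/NW$ is abelian. In this quotient $\bar u_i=u_i^{-1}$, so each $F_u$ is abelian by (R2). Let $(a,b)$ be a positive basis of either lattice. Relation (R3) for $(a,b)$ and $(\bar a,\bar b)$ shows that $a_i$ commutes with $b_i$. Then (R1) for $a+b$ gives
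\[
 a_1b_1a_2b_2=a_3^{-1}b_3^{-1}=a_1a_2b_1b_2 .
\]
So $b_1$ commutes with $a_2$, and likewise $a_1$ commutes with $b_2$. By (R3) the groups $F_a$ and $F_b$ generate all $F_u$ for this lattice, and we are done. \qed

\medskip

{\em Proof of theorem~\ref{thm:main}.} By propositions~\ref{prop:smoothing}, \ref{prop:relations} and~\ref{prop:solvable} there is an admissible surface with solvable fundamental group. Delzant has shown that a solvable fundamental group of a compact K\"ahler manifold is virtually nilpotent~\cite{De}. By lemma~\ref{lem:admissible} and proposition~\ref{prop:commensurable} the group $\pi_1(Y/B)$ is then virtually nilpotent as well. The same holds for $\pi_1(S)$, since $\hat Y$ is a finite \'etale cover of both $Y/B$ and $S$.

If $\pi_1(S)$ were virtually abelian, some finite \'etale cover $Y'$ of $Y$ would have a free abelian fundamental group. The cup product would then embed
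\[
 \textstyle\bigwedge^2H^1(Y',\bbC)=H^2(\pi_1(Y'),\bbC)
\]
into $H^2(Y',\bbC)$. But the holomorphic two-forms on the two factors of $A\times A$ give independent elements on the left, whereas on $Y$ both are multiples of the pull-back of the two-form on $Z$. \qed

\medskip

{\em Proof of corollary~\ref{cor:main}.} Virtually nilpotent groups are amenable, so the value eight is attained by $S$. For $K^2=9$ the fundamental group is a cocompact lattice in $PU(2,1)$ by the theorem of Yau and Miyaoka, see~\cite[sect.~2]{BCP}, and hence not amenable.

The morphism $Y\to A\times A$ is finite, so $Y\times_{A\times A}\bbC^4$ is Stein. Any covering space of a Stein manifold is Stein, and this applies to the universal cover of $S$. Finally, by Lyons and Sullivan~\cite{LS} a nilpotent cover of a compact Riemannian manifold has no nonconstant bounded harmonic function, and holomorphic functions are harmonic for any K\"ahler metric. \qed

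\end{document}
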